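# Poincaré profiles of all hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a non-elementary hyperbolic group whose boundary has conformal dimension $Q$. We prove that its $L^p$-Poincaré profile is $r^{1-1/\max\{p,Q\}+o(1)}$ for every $1\le p<\infty$. If $Q>1$ is attained, all the profiles are determined up to constants. We also show that the critical exponent of the Poincaré profiles of the hyperbolic cone over any compact Ahlfors regular space $Z$ is $\max\{1,\operatorname{Confdim}Z\}$. It follows that conformal dimension is monotone under regular maps between hyperbolic groups. This answers questions of Hume–Mackay–Tessera and Hume–Mackay.

## 1. Introduction

For a finite graph $\Gamma$ and $1\le p<\infty$, let $h^p(\Gamma)$ be the minimum of $\|\nabla u\|_p/\|u\|_p$ over non-zero functions $u$ of mean zero on the vertices. Here $|\nabla u|(xy)=|u(x)-u(y)|$, and $h^p=0$ for a single vertex. The *Poincaré profile* of a bounded degree graph $X$ is
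$$\Lambda^p_X(r)=\sup\{|\Gamma|\,h^p(\Gamma):\Gamma\subset X,\ |\Gamma|\le r\}.$$
This agrees with the definition of Hume, Mackay and Tessera [HMT1] up to a constant factor.

The *separation profile* $\operatorname{sep}_X(r)$ of [BST] is the least $m$ such that every subgraph $\Gamma$ with at most $r$ vertices can be cut into components of size at most $|\Gamma|/2$ by deleting at most $m$ vertices. A map of bounded degree graphs is *regular* if it is Lipschitz and its fibres have bounded size. Coarse embeddings and inclusions of finitely generated subgroups are regular.

We use three facts from [HMT1, Theorems 1 and 9, Propositions 3 and 5].

* **(F1)** A regular map $X\to X'$ gives $\Lambda^p_X(r)\le C\Lambda^p_{X'}(Cr+C)+C$.
* **(F2)** $\Lambda^1_X$ and $\operatorname{sep}_X$ bound each other in the same sense, and $\Lambda^1_X\le C\Lambda^p_X$.
* **(F3)** The 3-regular tree has $\Lambda^p(r)\asymp r^{1-1/p}$.

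The (Ahlfors regular) *conformal dimension* $\operatorname{Confdim}Z$ is the infimum of those $D$ for which $Z$ is quasisymmetric to an Ahlfors $D$-regular space. It is *attained* if the infimum is a minimum. Following [HM], put
$$p_\Lambda(X)=\inf\{p\ge1:\Lambda^p_X(r)=O(r^{1-1/p})\}.$$

### Previous results

Let $G$ be a non-elementary hyperbolic group and $Q=\operatorname{Confdim}\partial G$.

*Upper bounds.* The bound $\Lambda^p_G(r)\le r^{1-1/\max\{p,Q\}+o(1)}$ was proved in [HMT1, Theorem 11] with an equivariant conformal dimension in place of $Q$. It was proved with $Q$ itself in [HMT2].

*Matching lower bounds.* For all $p$, these were known when $Q$ is attained by a metric with a 1-Poincaré inequality, as for rank one symmetric spaces and Bourdon's buildings [HMT1, Theorems 12 and 13], [HMT2]. If $Q>1$ is merely attained, a theorem of Bonk and Kleiner [BK] supplies a $Q$-Poincaré inequality. This settles $p=Q$ [HM, proof of Theorem 1.7], and by [KZ] also $p$ slightly below $Q$.

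*General lower bounds.* Hume–Mackay [HM] and Bensaid–Genevois–Tessera [BGT] proved $\operatorname{sep}_G(r)\ge cr^\alpha$ for *some* $\alpha>0$, when $G$ is one-ended, is not virtually Fuchsian and does not split over a two-ended subgroup.

*Critical exponents.* Hume and Mackay [HM] proved $p_\Lambda=\operatorname{Confdim}$ for cones over products $Z\times[0,1]$ and for diagonalisable Heintze groups $\mathbb R^n\rtimes\mathbb R$. In [HMT2, Question 8.6] and [HM, Question 1.4] it is asked for which compact Ahlfors regular spaces this equality holds, and whether it holds for all hyperbolic groups. Question 1.5 of [HM] asks whether conformal dimension is monotone under regular maps of hyperbolic groups. For coarse embeddings, Pansu [P] proved the weaker statement in which an $L^p$-cohomological dimension replaces the conformal dimension of the source.

### New results

**Theorem A.** *Let $G$ be any non-elementary hyperbolic group and $Q=\operatorname{Confdim}\partial G$.*

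1. *For every $1\le p<\infty$,*
$$\lim_{r\to\infty}\frac{\log\Lambda^p_G(r)}{\log r}=1-\frac1{\max\{p,Q\}}.$$
*In particular, $\operatorname{sep}_G(r)=r^{1-1/Q+o(1)}$ if $Q\ge1$.*

2. *If $Q>1$ is attained, then*
$$\Lambda^p_G(r)\asymp\begin{cases}r^{1-1/Q},&1\le p<Q,\\ r^{1-1/Q}(\log r)^{1/Q},&p=Q,\\ r^{1-1/p},&p>Q.\end{cases}$$

The new content is the lower bound for $p<Q$ in both parts. Its proof uses no Poincaré inequality on the boundary. When $Q$ is not attained and $p\le Q$, we do not determine the factor $r^{o(1)}$.

**Theorem B.** *Let $Z$ be any compact Ahlfors regular space, $X$ its hyperbolic cone (the filling of §2), and $Q=\operatorname{Confdim}Z$. Then $p_\Lambda(X)=\max\{1,Q\}$. More precisely, for $1\le p<Q$,*
$$\limsup_{r\to\infty}\frac{\log\Lambda^p_X(r)}{\log r}\ \ge\ \frac{pQ-p}{pQ-p+Q}\ >\ 1-\frac1p.$$

Hume and Mackay obtained this exponent in the special case of round trees.

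**Corollary C.** *If there is a regular map $H\to G$ between non-elementary hyperbolic groups, then $\operatorname{Confdim}\partial H\le\operatorname{Confdim}\partial G$. In particular, this holds for every non-elementary hyperbolic subgroup $H\le G$, however distorted.*

### Method

In §3 we start from Carrasco Piaggio's description of conformal dimension by combinatorial modulus. We construct a random path whose congestion satisfies a weak-type bound at exactly the critical exponent. Such paths could all be parallel, so they do not yet obstruct small separators. In §4 we use the group to move a random point of the path to the origin. This essentially preserves the congestion bound, and it arranges the paths into large pencils, each with a common source. In §5, where there is no group, we link the paths by vertical geodesics instead.

Several ingredients have precedents. Submultiplicativity of modulus appears in [BoK, CP], and weak-type norms on fillings in [BSa, L]. The group action is used to spread a curve family in [BK]. The routing in §5 is modelled on the round tree computation of [HM].

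## 2. Hyperbolic fillings

Let $(Z,d)$ be a compact Ahlfors $D$-regular space, with $D>0$, scaled to have diameter $1/2$. Constants in $\lesssim$, $\asymp$, $O(1)$ and "bounded" depend only on $Z$, on $p$, and in §4 on a fixed quasi-isometry with a group. Balls in $Z$ are open.

For each $j\ge0$ choose a maximal $2^{-j}$-separated set $Z_j\subset Z$. The *filling* $X$ has vertices $v=(z_v,j)$ with $z_v\in Z_j$. We call $z_v$ the *centre* and $|v|=j$ the *level* of $v$, and put $r_v=2^{-j}$ and $B_v=B(z_v,2r_v)$. Distinct vertices are adjacent if their levels differ by at most one and their balls meet. There is a single vertex $o$ of level $0$.

By Ahlfors regularity, a ball of radius $t\ge2^{-j}$ contains $\lesssim(2^jt)^D$ centres of level $j$. In particular $X$ has bounded degree.

Give each $v\ne o$ a *parent*, of level $|v|-1$, whose centre is at distance less than $2r_v$ from $z_v$. The *ancestors* of $v$ are $v$, its parent, and so on. They form a geodesic from $v$ to $o$, and $B_v\subset B_a$ for each ancestor $a$. Hence the ancestors of two adjacent vertices at a common level are equal or adjacent. For a path $\eta$, let $\operatorname{Anc}(\eta)$ be the set of ancestors of its vertices.

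The following facts are standard; see [BP, §2] and [BSc]. The graph $X$ is Gromov hyperbolic. Quasisymmetric Ahlfors regular spaces have quasi-isometric fillings. If $Z$ is quasisymmetric to the boundary of a non-elementary hyperbolic group $G$, then $X$ is quasi-isometric to $G$. Finally, with $\Delta(v,w)=d(z_v,z_w)+r_v+r_w$,
$$d_X(v,w)=\log_2\frac{\Delta(v,w)^2}{r_vr_w}+O(1).$$
Computing Gromov products with this formula gives:

**(H)** If $\Delta(u,x)\asymp\Delta(u,x')\asymp\Delta(x,x')\asymp r_u$, then $u$ is within bounded distance of any geodesic $[x,x']$. If $o$ is within bounded distance of $[x,x']$, then $\Delta(x,x')\gtrsim1$.

Let $U$ be a finite non-empty set of vertices that is closed under taking ancestors. Let $\partial U$ be the set of vertices outside $U$ that are adjacent to $U$. For $x\notin U$, let $\pi(x)\in\partial U$ be the ancestor of $x$ of least level outside $U$.

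**Lemma 2.1.** *If $\eta$ is a path disjoint from $U$, then $\pi(\eta)$ lies in one component of the graph induced on $\partial U\cap\operatorname{Anc}(\eta)$.*

*Proof.* Let $x,x'$ be adjacent vertices of $\eta$, with $i=|\pi(x)|\le i'=|\pi(x')|$. If $i=i'$, the two projections are equal or adjacent.

Suppose $i<i'$, and note that $|x|\ge i'-1$. For $i\le j<i'$, the level $j$ ancestor of $x$ is outside $U$ and that of $x'$ is in $U$. So the former is in $\partial U$. These ancestors of $x$ form a path starting at $\pi(x)$, and its last vertex is adjacent to $\pi(x')$. ∎

The next upper bound is known [HMT2]. We include a short proof.

**Proposition 2.2.** *For $r\ge2$, $\Lambda^p_X(r)$ is $\lesssim r^{1-1/D}$ if $p<D$, is $\lesssim r^{1-1/D}(\log r)^{1/D}$ if $p=D$, and is $\lesssim r^{1-1/p}$ if $p>D$.*

*Proof.* Give the vertex set the doubling metric $\hat d(v,w)=d(z_v,z_w)+|r_v-r_w|$. Distinct vertices satisfy $\hat d(v,w)\ge r_v/2$, and adjacent ones satisfy $\hat d(v,w)\lesssim r_v$. Choose $M$ so that every $\hat d$-ball of radius $2t$ is covered by $M$ balls of radius $t/2$.

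Let $\Gamma$ be a subgraph with $r>2M$ vertices. Choose $t$ so that some ball $\hat B(c,t)$ contains at least $r/(2M)$ vertices of $\Gamma$, but no ball of radius $t/2$ does. Then $\hat B(c,2t)$ contains at most $r/2$ of them.

Let $u$ be a $1/t$-Lipschitz function to $[0,1]$ that equals $1$ on $\hat B(c,t)$ and $0$ off $\hat B(c,2t)$. If $u_\Gamma$ is its mean on $\Gamma$, then $\|u-u_\Gamma\|_p^p\gtrsim r$. Every $v\neq c$ in $\hat B(c,2t)$ has $r_v\le4t$. Counting level by level,
$$\|\nabla u\|_p^p\lesssim\sum_{v\in\Gamma\cap\hat B(c,2t)}\min\{1,r_v/t\}^p\lesssim1+\sum_{i\ge0}\min\{r,2^{Di}\}2^{-pi}.$$
In the three cases this is $\lesssim r^{1-p/D}$, $\lesssim\log r$ and $\lesssim1$ respectively. ∎

## 3. A random path with critical congestion

In §§3–5 assume $Q=\operatorname{Confdim}Z>1$, and put
$$q=\frac Q{Q-1},\qquad \varepsilon=D-Q\ge0.$$

### Crossings

Let $b$ be a vertex. Say that $v$ is *under* $b$ if $|v|\ge|b|$ and $d(z_v,z_b)<8r_b$. Its *depth* is then $|v|-|b|$. There are $\lesssim2^{Dj}$ vertices of depth $j$ under $b$.

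A *$b$-crossing of depth $\ell\ge1$* is a simple path $\gamma$ in level $|b|+\ell$ such that

* its first vertex has centre in $B(z_b,2r_b)$, and
* its last vertex is its only vertex with centre outside $B(z_b,4r_b)$.

All its centres lie in $B(z_b,6r_b)$, and the centres of its two ends are more than $2r_b$ apart. Its *cone* $C_b(\gamma)$ is the set of vertices of $\operatorname{Anc}(\gamma)$ of level at least $|b|$. These are all under $b$. We need two observations.

**(C1)** If $v\in C_b(\gamma)$ has depth $j$ with $2\le j<\ell$, then some subpath of $\gamma$, possibly reversed, is a $v$-crossing of depth $\ell-j$.

Indeed, $\gamma$ has a centre in $B(z_v,2r_v)$, and one of its ends has centre at distance more than $r_b\ge4r_v$ from $z_v$.

**(C2)** Any geodesic between two vertices of $C_b(\gamma)\cup\{b\}$ lies in a bounded neighbourhood of $C_b(\gamma)$.

This follows from hyperbolicity, because the cone is a union of geodesics that start within bounded distance of $b$.

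### Modulus

The *$p$-modulus* of a family of paths in a finite graph is the minimum of $\sum_x\rho(x)^p$ over all $\rho\ge0$ with $\sum_{x\in\gamma}\rho(x)\ge1$ for every path $\gamma$ of the family. Let $M_p(\ell)$ be the supremum over $b$ of the $p$-modulus of the $b$-crossings of depth $\ell$.

Our main external input is the following theorem. It was also obtained by Keith and Kleiner in unpublished work; see also [M].

**Theorem 3.1 (Carrasco Piaggio [CP]).** *For suitable fixed constants $a,\lambda>1$, take maximal $a^{-k}$-separated sets $Y_k\subset Z$, and join two points of $Y_k$ if their balls of radius $\lambda a^{-k}$ meet. Let $\widetilde M_p(k)$ be the supremum, over $i$ and $y\in Y_i$, of the $p$-modulus of the paths in $Y_{i+k}$ from $B(y,a^{-i})$ to the complement of $B(y,2a^{-i})$. Then*
$$\operatorname{Confdim}Z=\inf\{p:\liminf_k\widetilde M_p(k)=0\}.$$

Whatever the values of $a$ and $\lambda$, this implies
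$$\limsup_{\ell\to\infty}M_p(\ell)>0\qquad(1<p<Q).\tag{3.1}$$

To see this, given $i$ and a large $k$, let $j$ be least with $2^{-j}\le a^{-i}/10$, and let $j'$ be greatest with $2^{-j'}\ge2\lambda a^{-i-k}$. Then $j'-j=k\log_2a+O(1)$. Send each point of $Y_{i+k}$ to a nearest centre of level $j'$. This map has bounded fibres and sends neighbours to equal or adjacent vertices. For fixed $y$, the image of each path in Theorem 3.1 contains a $b$-crossing for one of boundedly many $b$ of level $j$. Pulling back the sum of the optimal weights for these $b$ bounds the modulus of the family by $CM_p(j'-j)$. This proves (3.1).

**Lemma 3.2.** *Let $P\subset Z$ be finite. The number of vertices $v$ for which $B(z_v,7r_v)$ contains two points of $P$ at distance at least $r_v$ is $\lesssim|P|$.*

*Proof.* Choose nested maximal $2^{-j}$-separated subsets $P_j\subset P$, for $j\in\mathbb Z$. Let $v$ be as stated, with $|v|=j$. The two points are within $r_v/4$ of two distinct points of $P_{j+2}$. These lie in $B(z_v,8r_v)$, so they cannot both belong to $P_{j-4}$. Thus $B(z_v,8r_v)$ meets $P_{j+2}\setminus P_{j-4}$.

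A given point lies in this difference for at most six values of $j$. For each such $j$ it lies in boundedly many of the balls $B(z_v,8r_v)$ of level $j$. ∎

**Proposition 3.3.** *For every $m\ge1$ there are a vertex $b$, an integer $\ell\ge m$, and a random $b$-crossing $\gamma$ of depth $\ell$, such that $f(v)=\mathbb P(v\in C_b(\gamma))$ satisfies*
$$\#\{v:f(v)\ge t\}\lesssim t^{-q},\qquad\sum_{v:\,f(v)\ge t}f(v)\lesssim t^{1-q}\qquad\text{for all }t\ge1/m.\tag{3.2}$$
*The constants do not depend on $m$.*

*Proof.* Let $E_\ell\in(0,\infty]$ be the infimum of $\sum_x\mathbb P(x\in\gamma)^q$ over all $b$ and all random $b$-crossings $\gamma$ of depth $\ell$. For a non-empty finite path family, the minimax theorem gives
$$\operatorname{Mod}_Q^{-1/Q}=\max_{\rho\ge0,\ \|\rho\|_Q\le1}\ \min_{\mathbb P}\ \sum_x\rho(x)\mathbb P(x\in\gamma)=\min_{\mathbb P}\Big(\sum_x\mathbb P(x\in\gamma)^q\Big)^{1/q}.$$
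Hence $E_\ell=M_Q(\ell)^{-q/Q}$.

For $p<Q$, Hölder's inequality gives $M_p(\ell)\lesssim2^{D\ell(1-p/Q)}M_Q(\ell)^{p/Q}$. If $M_Q(\ell)$ decayed exponentially, this would contradict (3.1) for $p$ close to $Q$. Therefore $\liminf_\ell2^{-\ell/L}E_\ell=0$ for every $L\ge1$.

Fix a large integer $L\ge m$. Choose $\ell>L$ at which $2^{-\ell/L}E_\ell$ is finite and no larger than any earlier term. Then
$$E_{\ell-j}\ge E_\ell/2\qquad(0\le j\le L).$$
Choose $b$ and $\gamma$ with $\sum_x\mathbb P(x\in\gamma)^q\le2E_\ell$. Let $\omega$ be the probability measure on $Z$ that gives $z_x$ mass proportional to $\mathbb P(x\in\gamma)^q$.

Suppose $f(v)>0$ and $v$ has depth $j\in[2,L]$. Conditioning on $v\in C_b(\gamma)$ and applying (C1) gives a random $v$-crossing of depth $\ell-j$. By the definition of $E_{\ell-j}$,
$$\omega(B(z_v,6r_v))\ge\frac{f(v)^qE_{\ell-j}}{2E_\ell}\ge\frac{f(v)^q}4.\tag{3.3}$$

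Now let $0<t\le1$, and let $v$ have depth in $[2,L-4]$ and $f(v)\ge t$. Whenever $v\in C_b(\gamma)$, take the two ends of a $v$-crossing in $\gamma$ and their ancestors at level $|v|+4$. There are boundedly many possible pairs of ancestors, so some such pair $v',v''$ has $f(v'),f(v'')\gtrsim t$.

The balls $B(z_{v'},6r_{v'})$ and $B(z_{v''},6r_{v''})$ lie within $r_v/2$ of the respective ends of a $v$-crossing. So they are contained in $B(z_v,7r_v)$ and are at least $r_v$ apart. By (3.3), each has $\omega$-measure $\gtrsim t^q$.

Let $P$ consist of $2\lceil t^{-q}\rceil$ independent samples from $\omega$. With probability $\gtrsim1$, the first half of the sample meets the first ball and the second half meets the second ball. Taking expectations in Lemma 3.2 shows that the number of such $v$ is $\lesssim t^{-q}$. Depths $0$ and $1$ contribute boundedly many further vertices. Thus at most $C_0t^{-q}$ vertices of depth at most $L-4$ have $f\ge t$, where $C_0$ does not depend on $L$.

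Take $L>C_0m^q+4$. The function $f$ does not decrease on passing to ancestors of non-negative depth. So a vertex of depth at least $L-4$ with $f\ge1/m$ would have too many ancestors with $f\ge1/m$. This proves the first bound in (3.2). The second follows by summing over dyadic ranges of $f$, since $q>1$. ∎

### A random point on the path

Given $\gamma$, choose $\sigma$ uniformly in $[2r_b,4r_b]$. Let $\xi$ be the first vertex of $\gamma$ with $d(z_b,z_\xi)\ge\sigma$, and let $\xi_j$ be its ancestor of depth $j$.

Consecutive centres of $\gamma$ are less than $4r_\xi$ apart. So $\xi_j=a$ forces $|d(z_b,z_a)-\sigma|<6r_a$. Therefore
$$\mathbb P(\xi_j=a\mid\gamma)\le6\cdot2^{-j}\,\mathbf 1_{\{a\in C_b(\gamma)\}}.\tag{3.4}$$

In §§4–5, $n$ is a large integer, and $b,\gamma,f$ come from Proposition 3.3 with $m=2^{n^2}$. Every threshold at which we use (3.2) is at least $2^{-O(n)}$, so it is allowed. Depth always refers to $b$.

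## 4. The separation profile of a group

**Theorem 4.1.** *Suppose that $X$ is quasi-isometric to a finitely generated group $G$, and that $5\varepsilon<Q-1$. Then for all large $r$,*
$$\operatorname{sep}_X(r)\gtrsim r^{(Q-1-5\varepsilon)/D}.$$

*Proof.* Let $\phi:X\to G$ and $\psi:G\to X$ be quasi-isometries of vertex sets, with $\psi(1)=o$. For each vertex $y$ define
$$T_y(v)=\psi\big(\phi(y)^{-1}\phi(v)\big).$$
The maps $\phi$ and $\psi$ have bounded fibres. This gives the only two properties of the group that we use.

* **(T1)** The $T_y$ are quasi-isometries of $X$ with uniform constants, and $T_y(y)=o$. In particular their fibres are uniformly bounded.
* **(T2)** For any vertices $a,w$, there are boundedly many $y$ with $T_y(a)=w$.

Put $N=2n$ and $\tau=2^{\varepsilon N-(Q-1)n}$. We will use the identities
$$D(q-1)-q=\varepsilon(q-1),\qquad\tau^{1-q}\,2^{\varepsilon(q-1)N}=2^n.\tag{4.1}$$

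Let $Y=\xi_N$, and define
$$\mu(y)=\mathbb P(Y=y),\qquad f(y,v)=\mathbb P\big(Y=y,\ v\in C_b(\gamma)\big).$$
By (3.4), for every $a$ of depth $j\le N$,
$$f(y,v)\le6\cdot2^{-N}f(v),\qquad\sum_{y\text{ with ancestor }a}f(y,v)\le6\cdot2^{-j}f(v).\tag{4.2}$$

Let $\eta$ be the random path obtained by joining the $T_Y$-images of consecutive vertices of $\gamma$ by geodesics. By (C1), $\gamma$ contains a $Y$-crossing $\gamma_Y$. Let $\eta_Y$ be the corresponding subpath of $\eta$. Write $[A]_R$ for the closed $R$-neighbourhood of $A$ in $X$. There is a bounded $R$ such that
$$\operatorname{Anc}(\eta)\subset[T_Y(C_b(\gamma))]_R,\qquad\operatorname{Anc}(\eta_Y)\subset[T_Y(C_Y(\gamma_Y))]_R.\tag{4.3}$$
Indeed, the ancestors of a vertex of $\eta$ form a geodesic from $o=T_Y(Y)$ to a point near $T_Y(x)$, for some $x\in\gamma$. By the Morse lemma this geodesic stays near $T_Y([Y,x])$. By (C2), $[Y,x]$ stays near $C_b(\gamma)$, and it stays near $C_Y(\gamma_Y)$ if $x\in\gamma_Y$.

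**Step 1: the congestion of $\eta$.** Let $F(w)=\mathbb P(w\in\operatorname{Anc}(\eta))$. We claim that
$$\#\{w:F(w)>\tau\}\lesssim2^n/\tau\le2^{Dn}.\tag{4.4}$$
By (4.3),
$$F(w)\le\sum_{(y,v):\ d_X(T_yv,\,w)\le R}f(y,v).\tag{4.5}$$

Consider only pairs with $f(y,v)>0$. Both vertices are under $b$, so $r_y\le\Delta(y,v)\lesssim r_b$. Let $a=a(y,v)$ be the deepest ancestor of $y$ with $r_a\ge\min\{\Delta(y,v),r_b\}$. Then $a$ is under $b$, $r_a\asymp\Delta(y,v)$, and $d(z_a,z_v)\lesssim r_a$. By (H), $a$ is within bounded distance of $[y,v]$. Say that the pair has *type* $k\in\{0,\dots,N\}$ if $a$ has depth $N-k$.

We make two counts.

(i) *For fixed $w$, at most $C(k+1)2^{D(N-k)}$ pairs of type $k$ occur in (4.5).* There are $\lesssim2^{D(N-k)}$ choices for $a$. By (T1) and the Morse lemma, $T_y(a)$ is within bounded distance of a fixed geodesic $[o,w]$, and within $O(k+1)$ of $o$. This leaves $\lesssim k+1$ choices for $T_y(a)$. Given $a$ and $T_y(a)$, there are boundedly many $y$ by (T2). Given $y$, there are boundedly many $v$ by (T1).

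(ii) *For fixed $v$, the sum of $f(y,v)$ over pairs of type $k$ is $\lesssim2^{k-N}f(v)$.* Only boundedly many $a$ of depth $N-k$ satisfy $d(z_a,z_v)\lesssim r_a$, and (4.2) applies to each.

Put $t_k=c\,\tau(k+1)^{-3}2^{-D(N-k)}$. Call a pair of type $k$ *heavy* if $f(y,v)>t_k$. By (i), if the constant $c$ is small, the pairs that are not heavy contribute at most $\tau/2$ to (4.5). Each pair occurs in (4.5) for boundedly many $w$. By (4.2), a heavy pair of type $k$ has $f(v)\ge2^Nt_k/6$. Using (ii), (3.2) and (4.1),
$$\begin{aligned}\tau\,\#\{F>\tau\}&\lesssim\sum_{\text{heavy}}f(y,v)\lesssim\sum_{k=0}^N2^{k-N}(2^Nt_k)^{1-q}\\&\lesssim\tau^{1-q}2^{\varepsilon(q-1)N}\sum_{k\ge0}(k+1)^{3(q-1)}2^{-(D(q-1)-1)k}\lesssim2^n.\end{aligned}$$
The series converges because $D(q-1)\ge q>1$. This proves (4.4).

**Step 2: the subgraph.** Let
$$U=\{w:|w|\le n\}\cup\{w:F(w)>\tau\},$$
and let $\Gamma$ be the graph induced on $\partial U$. The set $U$ is closed under taking ancestors, and $|U|,|\Gamma|\lesssim2^{Dn}$.

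Every vertex of $U$ has level less than $|U|$. Since $\gamma$ has depth at least $2^{n^2}$, (T1) shows that every vertex of $\eta$ has level $\gtrsim2^{n^2}$. So for large $n$ the path $\eta$ avoids $U$, and Lemma 2.1 applies to it.

The next two steps prove the following.

**Claim.** *If $S\subset\partial U$ has $|S|\le1/(10\tau)$, and every component of $\Gamma-S$ has at most $s$ vertices, then $s\gtrsim2^n/\tau$.*

**Step 3: paths with the same $Y$ have a common source.** One end $x$ of $\gamma$ satisfies $d(z_x,z_Y)>r_b$. By (H), $b$ is within bounded distance of $[Y,x]$. By the Morse lemma, there is a bounded $R'$ such that
$$\text{the vertex }T_Y(x)\text{ of }\eta\text{ has an ancestor within }R'\text{ of }T_Y(b).\tag{4.6}$$

Let $\mathcal B$ be the set of $y$ with $d_X(T_yb,U)\le R'$. By (T2), $|\mathcal B|\lesssim2^{Dn}$. Apply (3.4), and then (3.2) with $t=2^{-Dn/q}$:
$$\mathbb P(Y\in\mathcal B)\lesssim2^{-N}\sum_{y\in\mathcal B}f(y)\lesssim2^{-N}\big(|\mathcal B|t+t^{1-q}\big)\lesssim2^{(D/Q-2)n}.$$
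This tends to $0$, because $D<2Q$.

Since $Y$ takes $\lesssim2^{DN}$ values, there is a constant $\kappa>0$ with $\mathbb P(\mu(Y)<\kappa2^{-DN})\le1/10$. Call $y$ *good* if $y\notin\mathcal B$ and $\mu(y)\ge\kappa2^{-DN}$. Let $\mathcal E$ be the event that $Y$ is good and $\operatorname{Anc}(\eta)\cap S=\emptyset$. As $F\le\tau$ on $S$, we have $\mathbb P(\mathcal E)\ge1/2$ for large $n$.

For good $y$ define three deterministic sets:

* $P_y$ is the union of the components of $\Gamma-S$ that contain $\pi(w)$ for some $w$ within $R'$ of $T_y(b)$;
* $W_y$ is the set of level $n$ ancestors of vertices of $P_y$;
* $V_y$ is the set of vertices $v$ under $y$ with $T_y(v)\in[W_y]_R$.

The set $P_y$ is a union of boundedly many components. So each of the three sets has size $\lesssim s$.

Suppose $\mathcal E$ occurs. By Lemma 2.1, $\pi(\eta)$ lies in one component of $\Gamma-S$. The ancestor in (4.6) is outside $U$, so it has the same projection as $T_Y(x)$. Hence $\pi(\eta)\subset P_Y$, and all level $n$ ancestors of vertices of $\eta$ lie in $W_Y$.

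By (H), $Y$ is within bounded distance of a geodesic joining the ends of $\gamma_Y$. So $o$ is within bounded distance of a geodesic joining the ends of $\eta_Y$. These ends have level $\gtrsim2^{n^2}$, so by (H) their centres are at distance $\gtrsim1$. The level $n$ ancestors of the vertices of $\eta_Y$ form a connected set, so there are $\gtrsim2^n$ of them.

By (4.3), each of these ancestors is within $R$ of $T_Y(v)$ for some $v\in C_Y(\gamma_Y)\subset C_b(\gamma)$. Such a $v$ belongs to $V_Y$, and it accounts for boundedly many of the ancestors. Thus $|V_Y\cap C_b(\gamma)|\gtrsim2^n$ on $\mathcal E$. Taking expectations, there is a constant $c_1>0$ with
$$\sum_{y\text{ good}}\ \sum_{v\in V_y}f(y,v)\ge c_12^n.\tag{4.7}$$

**Step 4: these paths are spread out.** Let $A\ge1$ be a constant. The terms of (4.7) with $f(y,v)\le A\tau\mu(y)$ have sum $\lesssim A\tau s$.

By (4.2), every other term has $f(v)\ge A\kappa\tau2^{(1-D)N}/6$. Each $v$ is under boundedly many $y$ of depth $N$. So by (4.2), (3.2) and (4.1), these other terms have sum
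$$\lesssim2^{-N}\big(A\tau2^{(1-D)N}\big)^{1-q}=A^{1-q}2^n,$$
with a constant independent of $A$. Fix $A$ so large that this sum is at most $c_12^n/2$. Then (4.7) gives $\tau s\gtrsim2^n$, which proves the Claim.

**Step 5: conclusion.** Let $s=c_22^n/\tau$, where $c_2>0$ is smaller than the constant in the Claim. Starting from $\Gamma$, repeatedly take a component with more than $s$ vertices and cut it into pieces of at most half its size. Each cut deletes at most $\operatorname{sep}_X(|\Gamma|)$ vertices.

For each $i\ge0$, the components that get cut and have size in $(2^is,2^{i+1}s]$ are pairwise disjoint. So there are at most $2|\Gamma|/s$ cuts in all. By the Claim, more than $1/(10\tau)$ vertices are deleted. Hence
$$\operatorname{sep}_X(C2^{Dn})\ge\operatorname{sep}_X(|\Gamma|)\ge\frac s{20\tau|\Gamma|}\gtrsim2^{(1-D)n}\tau^{-2}=2^{(Q-1-5\varepsilon)n}.$$
This holds for every large $n$, and $\operatorname{sep}_X$ is non-decreasing. ∎

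## 5. Arbitrary Ahlfors regular spaces

We first turn small Poincaré constants into random partitions.

**Lemma 5.1.** *Let $\Gamma$ be a finite graph, $s\ge1$ and $1\le p<\infty$. Suppose every induced subgraph with more than $s$ vertices has $L^p$-Poincaré constant at most $h$. Then there is a random partition of the vertices into parts of size at most $s$ such that the probabilities $\rho(e)$ that an edge $e$ joins different parts satisfy*
$$\|\rho\|_p\le4p\,h\,|\Gamma|^{1/p}\log_2|\Gamma|.$$

*Proof.* For each vertex set $A$ with $|A|>s$, there is $u_A:A\to[0,1]$ with maximum $1$, supported on at most half of $A$, and with $\|\nabla u_A\|_p\le2h\|u_A\|_p$. To find it, let $g$ realise the Poincaré constant of $A$, and let $c$ be a median of $g$. Then $\|g\|_p\le2\|g-c\|_p$ and
$$\|\nabla(g-c)_+\|_p^p+\|\nabla(g-c)_-\|_p^p\le\|\nabla g\|_p^p.$$
So a multiple of one of $(g-c)_\pm$ will do.

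Start with the trivial partition. Split each part $A$ with $|A|>s$ into $\{u_A^p>t\}$ and its complement, where $t$ is a fresh uniform variable in $(0,1)$. Repeat until all parts have size at most $s$. Let $w_A$ be the probability that $A$ is split during this process.

A vertex $x$ can fall into the first piece of a split at most $\log_2|\Gamma|$ times, since its part at least halves each time. Therefore
$$\sum_{A\ni x}w_Au_A(x)^p\le\log_2|\Gamma|.\tag{5.1}$$
For an edge $e=xy$, the mean value theorem, Hölder's inequality and (5.1) give
$$\rho(e)=\sum_{A\ni x,y}w_A|u_A(x)^p-u_A(y)^p|\le p\Big(\sum_{A\ni x,y}w_A|\nabla u_A|(e)^p\Big)^{1/p}(2\log_2|\Gamma|)^{1-1/p}.$$
Take $p$-th powers and sum over $e$. By (5.1) again,
$$\sum_Aw_A\|\nabla u_A\|_p^p\le(2h)^p\sum_Aw_A\|u_A\|_p^p\le(2h)^p|\Gamma|\log_2|\Gamma|,$$
and the lemma follows. ∎

**Theorem 5.2.** *Let $1\le p<Q$, and suppose that $\beta=Q-(D-1)(1-p/Q)$ is positive. Then*
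$$\limsup_{r\to\infty}\frac{\log\Lambda_X^p(r)}{\log r}\ge1-\frac{1+\varepsilon}\beta.$$

*Proof.* Put $k=\lfloor(1-p/Q)n\rfloor$, $K=n^Q$ and $\theta_j=K2^{-(Q-1)j}$. The set
$$U=\{v:|v|<|b|+n\}\cup\{v:f(v)>\theta_n\}$$
is closed under taking ancestors. By (3.2), its second part has $\lesssim2^{Qn}$ elements. Their depths are therefore $\lesssim2^{Qn}$, so $\gamma$ avoids $U$ for large $n$.

Let $\Gamma$ be the graph induced on $\{v\in U\cup\partial U:f(v)>0\}$. Each of its vertices is under $b$. Each either has depth at most $n$, or is equal or adjacent to a vertex with $f>\theta_n$. So $|\Gamma|\lesssim2^{Dn}$.

Given $\gamma$, choose two independent points $\xi,\xi'$ as in (3.4). Let $\mathcal G$ be the event that $f(\xi_j)\le\theta_j$ for $k\le j\le n$, and that $f(\xi'_n)\le\theta_n$. By (3.4) and (3.2),
$$\mathbb P(f(\xi_j)>\theta_j)\lesssim2^{-j}\theta_j^{1-q}=n^{-q}.$$
As $q>1$, we have $\mathbb P(\mathcal G)\ge3/4$ for large $n$.

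On $\mathcal G$ we have $\pi(\xi)=\xi_n$ and $\pi(\xi')=\xi_n'$. By Lemma 2.1 there is then a path $\alpha$ in $\Gamma$ from $\xi_k$ to $\xi'_n$. It consists of the vertical segment $\xi_k,\dots,\xi_n$, followed by a path in $\partial U\cap C_b(\gamma)$.

Let $g(v)=\mathbb P(\mathcal G,\ v\in\alpha)$, and let $p'$ be the exponent conjugate to $p$. At depth $j$, the vertical segment contributes to $g$ a function of total mass at most $1$, which is bounded by $6K2^{-Qj}$ because of (3.4). The $\ell^{p'}$-norm of this function is at most $(6K2^{-Qj})^{1/p}$. The rest of $\alpha$ contributes at most $\theta_n$ at each vertex. Hence
$$\|g\|_{p'}\lesssim K2^{-Qk/p}+\theta_n|\Gamma|^{1/p'}.\tag{5.2}$$

Put $s=cK^{-1}2^{Qn-(D-1)k}=2^{(\beta+o(1))n}$, where $c$ is a small constant. Let $h$ be the largest $L^p$-Poincaré constant of an induced subgraph of $\Gamma$ with more than $s$ vertices, or $0$ if there is none. Take the partition of Lemma 5.1, independently of $\gamma,\xi,\xi'$.

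By (3.4), $\mathbb P(\xi_k=a,\ \xi'_n=w)\le36\cdot2^{-k-n}f(w)$. Fix the partition. Sum this bound over the $\lesssim2^{Dk}$ choices of $a$, and over the at most $s$ vertices $w$ in the part of $a$ with $f(w)\le\theta_n$. This gives
$$\mathbb P(\mathcal G,\ \xi_k\text{ and }\xi'_n\text{ in the same part})\lesssim2^{Dk}\,s\,2^{-k-n}\theta_n=c.$$
Choose $c$ so that this probability is at most $1/4$. Then, with probability at least $1/2$, $\mathcal G$ occurs and some edge of $\alpha$ joins different parts. By Hölder's inequality, Lemma 5.1 and (5.2),
$$1\lesssim\|\rho\|_p\|g\|_{p'}\lesssim h\,nK\big(2^{(Dn-Qk)/p}+2^{(D-Q+1)n}\big)\lesssim h\,nK\,2^{(1+\varepsilon)n}.$$
So some subgraph with $r>s$ vertices has Poincaré constant at least
$$2^{-(1+\varepsilon+o(1))n}\ge r^{-(1+\varepsilon)/\beta-o(1)}.$$
Since $r\to\infty$ as $n\to\infty$, the theorem follows. ∎

## 6. Proofs of the main results

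**Proof of Theorem A.** Choose Ahlfors $D$-regular spaces quasisymmetric to $\partial G$, with $D$ arbitrarily close to $Q$. Their fillings are quasi-isometric to $G$, so by (F1) their profiles are equivalent to those of $G$. Proposition 2.2 gives the upper bound in part 1.

The group $G$ contains a non-abelian free group. So (F1) and (F3) give $\Lambda^p_G(r)\gtrsim r^{1-1/p}$, which is the required lower bound for $p\ge Q$. For $1\le p<Q$, Theorem 4.1 and (F2) give
$$\Lambda_G^p(r)\gtrsim r^{(Q-1-5(D-Q))/D}.$$
Letting $D\to Q$ proves part 1.

If $Q>1$ is attained, take $D=Q$. The same arguments give every bound in part 2 except the lower bound at $p=Q$, which is known. By [BK, Theorem 1.3], an Ahlfors $Q$-regular metric attaining the conformal dimension of $\partial G$ is Loewner, so it satisfies a $Q$-Poincaré inequality. Then [HMT1, Theorem 13] gives $\Lambda^Q_G(r)\gtrsim r^{1-1/Q}(\log r)^{1/Q}$. ∎

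**Proof of Theorem B.** Replacing $Z$ by a quasisymmetric Ahlfors regular space changes $X$ only by a quasi-isometry. So we may again let $D\to Q$. Proposition 2.2 gives $p_\Lambda(X)\le\max\{1,Q\}$.

For $1\le p<Q$, the number $\beta$ in Theorem 5.2 tends to $(pQ-p+Q)/Q$, which gives the stated lower bound. This limit equals $p+(1-p/Q)>p$. Hence the exponent exceeds $1-1/p$, and $p_\Lambda(X)\ge Q$. ∎

**Proof of Corollary C.** By (F1) and Theorem A with $p=1$,
$$\max\{1,\operatorname{Confdim}\partial H\}\le\max\{1,\operatorname{Confdim}\partial G\}.$$
This is the claim unless $\operatorname{Confdim}\partial G<1$. In that case $\partial G$ is totally disconnected, so $G$ is virtually free. Asymptotic dimension is monotone under regular maps [BST, §6], and a hyperbolic group of asymptotic dimension one is virtually free. So $H$ is virtually free too, and both conformal dimensions are $0$. ∎
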